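# Quadratic Lie algebras classify Dubrovin–Novikov brackets of every order and simple classical W-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify non-degenerate Dubrovin–Novikov Poisson brackets of arbitrary order, in any number of components, homogeneous or not. Their germs correspond bijectively to finite-dimensional quadratic Lie algebras with a derivation and a distinguished subspace, and each bracket is given by an explicit formula. For homogeneous brackets, such a description was known only in orders at most three. The same method shows that every simple classical W-algebra is the Drinfeld–Sokolov reduction of a unique quadratic Lie algebra. It also answers a 1993 question of Fehér, O'Raifeartaigh and Tsutsui.

## 1. Introduction

Let $u(x)$ take values in an $n$-dimensional vector space $V$. Write $\partial$ for the total $x$-derivative, $u^i_s=\partial^su^i$, and a dot for the pairing of $V$ with $V^*$. A skew-adjoint differential operator $P$, from $V^*$-valued to $V$-valued functions, is *Hamiltonian* if

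$$\sum_{\mathrm{cyc}(a,b,c)}\int a\cdot P'[Pc]\,b\,dx=0 \tag{1}$$

for all test functions $a,b,c$. Here $P'[w]$ is the derivative of $P$ with respect to $u$ in the direction $w$ [Ol, Ch. 7].

We use two gradings. The *polynomial degree* gives each $u^i_s$ degree 1. The *differential degree* gives $u^i_s$ degree $s$ and $\partial$ degree 1.

A *quadratic Lie algebra* is a finite-dimensional Lie algebra $\mathfrak g$ with a non-degenerate invariant symmetric form $(\,,)$. A *Lie datum* $(\mathfrak g,D)$ is a quadratic Lie algebra with a skew-symmetric derivation $D$.

### 1.1 Dubrovin–Novikov brackets

A (non-degenerate) *DN bracket of order* $k\ge1$ is a real Hamiltonian operator such that:

- its coefficients are smooth in $u$ and polynomial in the derivatives of $u$;
- all its terms have differential degree at most $k$;
- the coefficient $g^{ij}(u)$ of $\partial^k$ is invertible.

It is *homogeneous* if all terms have differential degree exactly $k$. The problem of classifying these brackets up to changes of the coordinates $u$ goes back to Dubrovin and Novikov [DN].

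**Previous results.** Order 1 was settled in [DN]. Homogeneous brackets of orders 2 and 3 were reduced to finite-dimensional algebra by Potemin [Po], Doyle [Do] and Balandin–Potemin [BP]. Their projective classification was developed in [FPV, VV].

For homogeneous brackets of arbitrary order, three structural results were known.

- Doyle and Potemin proved that a certain associated connection is flat and torsion-free.
- Carlet and Casati [CC] found $k$ flat connections.
- In December 2026, Casati and Vitolo [CV] proved Mokhov's conjecture [Mo] that $P=\partial\circ Q\circ\partial$ in flat coordinates when $k\ge2$.

These are necessary conditions, and they leave the operator $Q$ undetermined. We determine all the brackets.

**Definition.** A *$k$-datum* is a real Lie datum with a subspace $V\subset\mathfrak g$ having the following property. Put $\mathfrak g_i=D^{i-1}V$ for $1\le i\le k$, and $\mathfrak g_i=0$ for $i>k$. Then

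$$\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_k,\qquad V^\perp=\mathfrak g_{\le k-1},\qquad[\mathfrak g_i,\mathfrak g_j]\subset\mathfrak g_{\le i+j}.$$

The datum is *graded* if $D^k=0$ and $[\mathfrak g_i,\mathfrak g_j]\subset\mathfrak g_{i+j}$.

Let $\iota:V\to\mathfrak g$ be the inclusion and $\pi:\mathfrak g\to V^*$ its adjoint. We identify $\mathfrak g_k$ with $V^*$ through $\pi$. For $u\in V$ and $1\le i<k$, let

$$A_i(u):\mathfrak g_i\to\mathfrak g_{i+1}$$

be the corresponding block of $D+\operatorname{ad}u$. It is an $n\times n$ matrix, affine in $u$ and invertible at $u=0$.

**Theorem A.**

1. *For every $k$-datum, the formula*
$$P=\big(\pi\,(\partial-D-\operatorname{ad}u)^{-1}\iota\big)^{-1} \tag{2}$$
*defines a DN bracket of order $k$ on the set where all $A_i(u)$ are invertible. The inverses are taken as formal pseudodifferential operators. For a graded datum,*
$$P=\partial\circ A_1(u)^{-1}\circ\partial\circ A_2(u)^{-1}\circ\cdots\circ A_{k-1}(u)^{-1}\circ\partial. \tag{3}$$
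2. *Near any point, every DN bracket of order $k$ has the form (2) in suitable smooth coordinates centred at that point. The bracket is homogeneous if and only if the datum is graded.*
3. *Two germs of DN brackets are equivalent under a change of coordinates if and only if their data are isomorphic.*

Thus, for each $n$ and $k$, the Jacobi identity reduces to finitely many linear and quadratic equations on constants. One should not expect a list of all solutions: that problem appears to be wild already for $k=3$, $n=5$ [FPV].

### 1.2 Classical W-algebras

Over $\mathbb C$, a polynomial Hamiltonian operator is the same as a Poisson vertex algebra structure on $\mathcal V=\mathbb C[u^i_s]$, with $\{u^i{}_\lambda u^j\}=P^{ji}(\lambda)$. Following [FOT], we call $(\mathcal V,L)$ a *classical W-algebra* if $L\in\mathcal V$ satisfies

$$\{L_\lambda L\}=(\partial+2\lambda)L+c\lambda^3,\qquad\{L_\lambda u^i\}=(\partial+\Delta_i\lambda)u^i+O(\lambda^3),$$

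with weights $\Delta_i\in\frac12\mathbb Z$, $\Delta_i\ge1$. It is *simple* if it has no non-zero proper Poisson vertex ideal. Its *centre* is the matrix of constant terms in the brackets of the generators.

Drinfeld–Sokolov reduction attaches a classical W-algebra $\mathcal W(\mathfrak g,f)$ to each quadratic Lie algebra with an $\mathfrak{sl}_2$-triple $(e,h,f)$; see [FOT, §2] and [DKV, Remark 8.4]. We allow the zero triple.

**Previous results.** Bowcock–Watts [BW] and Fehér–O'Raifeartaigh–Tsutsui [FOT] attached to a classical W-algebra a finite-dimensional *vacuum-preserving algebra*. They showed that it equals $\mathfrak g$ for reductions of a simple Lie algebra $\mathfrak g$. The paper [FOT] ends by asking whether a classical W-algebra is determined by its vacuum-preserving algebra and its centre.

De Sole, Kac and Wakimoto [DKW] conjectured that all suitably irreducible W-algebras with integer weights are reductions of simple Lie algebras. They proved such a classification for two generators, of weights $2$ and $\Delta>2$.

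**Theorem B.** *A classical W-algebra is simple if and only if its centre is non-degenerate. The simple classical W-algebras are, up to isomorphism preserving $L$, exactly the algebras $\mathcal W(\mathfrak g,f)$ with $\mathfrak g$ quadratic. The quadratic Lie algebra and its triple are unique up to isomorphism, and $\mathfrak g$ is the vacuum-preserving algebra.*

So the answer to the question in [FOT] is yes when the centre is non-degenerate. Example 8 shows that it is no in general, even when $c\ne0$.

The irreducibility hypothesis in [DKW] is phrased for a family with variable central charge. We do not treat that formulation, and assume simplicity of the algebra itself. Under this assumption, Corollary 7 extends their two-generator classification to any number of generators.

### 1.3 Method and credit

Lemma 2 has a parallel in Maltsev's Darboux theorem for averaged brackets [Ma, Theorem 2.1]. In terms of the phases $S$, the Jacobi identity there says that a functional form is closed. A homotopy operator gives a primitive. Invariance under the shifts $S\mapsto S+C$ is then used to obtain a primitive depending only on the physical fields $\nabla S$.

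Here the analogue of $\nabla S$ is $u=K(\partial)S$, where $K$ is the bracket frozen at a constant field. Constant shifts become shifts by elements of $\ker K$. A shift-invariant primitive is now obstructed, but among the positive polynomial degrees only in degree one. The obstruction is a Lie bracket on $\ker K$, and it is a complete invariant (Theorem C).

Lemma 2 is a version, for arbitrary non-degenerate $K$, of cohomology computations of Getzler [Ge] and De Sole–Kac [DK]. A similar vanishing statement is used in [CV]. The Lie algebra on $\ker K$ extends the construction of [BW, FOT] to brackets without conformal symmetry. The models in §4 are Dirac reductions of current algebras, as in [FOT].

## 2. A shift-invariant Poincaré lemma

We work over $\mathbb F=\mathbb R$ or $\mathbb C$. Fix a skew-adjoint operator $K=K(\partial)$ with constant coefficients and $\det K(\lambda)\not\equiv0$. Put

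$$\mathfrak g=\{a\in C^\infty(\mathbb R,V^*):Ka=0\},\qquad Da=a'.$$

By the Smith normal form, $\dim\mathfrak g=\deg\det K$. Since $K$ is skew-adjoint, there is a unique constant-coefficient bidifferential expression $\beta$ with

$$\partial\beta(a,b)=a\cdot Kb+b\cdot Ka. \tag{4}$$

It is symmetric. For $a,b\in\mathfrak g$ it is a constant, which we denote by $(a,b)$. Differentiating this constant shows that $D$ is skew.

**Lemma 1.** *The form $(\,,)$ on $\mathfrak g$ is non-degenerate.*

*Proof.* Let $b$ lie in its radical, and let $w$ be a $V$-valued test function. By the Smith normal form, $Ka=w$ has a solution that vanishes for $x\ll0$ and equals some $a_+\in\mathfrak g$ for $x\gg0$. By (4), $\int b\cdot w\,dx=(a_+,b)=0$. Hence $b=0$. ∎

We use the standard description of multivectors by odd variables [Ge, Ol]. Let

$$\mathcal A=\mathbb F[u^i_s]\otimes\Lambda[\theta_{i,s}],\qquad\theta_{i,s}=\partial^s\theta_i.$$

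Let $\mathcal A^{p,q}$ be the part of degree $p$ in the $u$'s and $q$ in the $\theta$'s. The map $\partial$ is injective on $\mathcal A^{p,q}$ for $p+q>0$. Put $\mathcal F^{p,q}=\mathcal A^{p,q}/\partial\mathcal A^{p,q}$, with projection $\int$. For $F$ of $\theta$-degree $q$, the Schouten bracket is

$$[\![F,G]\!]=\int\Big(\frac{\delta F}{\delta\theta}\cdot\frac{\delta G}{\delta u}+(-1)^q\frac{\delta F}{\delta u}\cdot\frac{\delta G}{\delta\theta}\Big).$$

We identify a skew-adjoint operator $P$ with $\frac12\int\theta\cdot P\theta$. Then (1) is equivalent to $[\![P,P]\!]=0$.

The differential $[\![K,\cdot\,]\!]:\mathcal F^{p,q}\to\mathcal F^{p-1,q+1}$ is induced by the odd derivation $d$ of $\mathcal A$ that commutes with $\partial$ and satisfies

$$du=K\theta,\qquad d\theta=0.$$

With $u=KS$ and $\theta=\delta S$, this is the de Rham differential on forms in $S$ that are invariant under shifts by $\mathfrak g$.

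We regard elements of $\mathcal A^{0,q}$ as alternating $q$-linear differential expressions in $V^*$-valued functions, using the determinant convention. Each element of $\mathcal F^{1,q}$ is uniquely of the form $\int u\cdot Z$ with $Z\in V^*\otimes\mathcal A^{0,q}$.

**Lemma 2.** *Let $F\in\mathcal F^{p,q}$ satisfy $dF=0$.*

(a) *If $p\ge2$, then $F$ is $d$-exact.*

(b) *Let $p=1$. Write $F=\int u\cdot Z$ and $d(u\cdot Z)=\partial T$. For $a,b_1,\dots,b_q\in\mathfrak g$,*
$$Z(b_1,\dots,b_q)\in\mathfrak g,\qquad T(a,b_1,\dots,b_q)=\big(a,Z(b_1,\dots,b_q)\big). \tag{5}$$
*Moreover, $F$ is $d$-exact if and only if $Z$ vanishes on $\mathfrak g^q$.*

*Proof.* We first compute the cohomology of $\mathcal A$. Put $U=\mathcal A^{1,0}$. By the Smith normal form, $d:U\to\mathcal A^{0,1}$ is injective, and evaluation on $\mathfrak g$ at $x=0$ identifies its cokernel with $\mathfrak g^*$.

Choose a complement $N$ to $dU$ in $\mathcal A^{0,1}$. Let $\kappa$ be the odd derivation that vanishes on $U$ and $N$ and satisfies $\kappa(dy)=y$ for $y\in U$. Then $d\kappa+\kappa d$ multiplies a monomial by its number of factors from $U\oplus dU$. This gives:

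(∗) A closed element of $\mathcal A^{p,q}$ with $p\ge1$ is exact. Evaluation $\mathcal A^{0,q}\to\Lambda^q\mathfrak g^*$ is surjective, and its kernel consists of the exact elements.

Now write $F=\int\varphi$ and $d\varphi=\partial T$ with $T\in\mathcal A^{p-1,q+1}$. Since $\partial\,dT=0$, we have $dT=0$. If $T=dY$, then $\varphi-\partial Y$ is closed, hence exact by (∗). So $F$ is exact whenever $T$ is. For $p\ge2$, $T$ is exact by (∗), which proves (a).

For (b), let $z=Z(b_1,\dots,b_q)$ with all $b_j\in\mathfrak g$, and let $a$ be an arbitrary function. Evaluating $\partial T=K\theta\cdot Z$ gives $\partial T(a,b_1,\dots,b_q)=Ka\cdot z$. By (4),

$$\partial\big(\beta(a,z)-T(a,b_1,\dots,b_q)\big)=a\cdot Kz.$$

As an operator acting on $a$, the left side is $\partial\circ C$ for a differential operator $C$, while the right side has order zero. Hence $C=0$ and $Kz=0$. This proves (5).

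If $Z$ vanishes on $\mathfrak g^q$, then $T$ is exact by (5) and (∗), so $F$ is exact. Conversely, every term of an exact density contains a factor $\partial^s(K\theta)^i$. This property survives integration by parts, so for exact $F$ the expression $Z$ vanishes on $\mathfrak g^q$. ∎

## 3. The formal classification

A *formal Hamiltonian operator with constant term $K$* is a series $P=K+P_1+P_2+\cdots$ with $P_p\in\mathcal F^{p,2}$ and $[\![P,P]\!]=0$. Equivalently,

$$2\,dP_p+\sum_{0<i<p}[\![P_i,P_{p-i}]\!]=0\qquad(p\ge1). \tag{6}$$

Two such operators are *equivalent* if they are related by a formal substitution

$$u\mapsto u+(\text{differential polynomials of polynomial degree}\ge2).$$

Write $P_1=\int u\cdot B$ and put $[a,b]=B(a,b)$. For compactly supported $u$, this means

$$\int a\cdot P_1b\,dx=\int u\cdot[a,b]\,dx. \tag{7}$$

**Theorem C.** *The bracket (7) makes $(\mathfrak g,D)$ a Lie datum. This gives a bijection between*

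- *equivalence classes of formal Hamiltonian operators with constant term $K$, and*
- *Lie brackets on $\mathfrak g=\ker K$ for which $(\,,)$ is invariant and $D$ is a derivation.*

We call $(\mathfrak g,D)$ the *vacuum datum* of $P$.

*Proof.* **The invariant.** Let $P_1=\int u\cdot B$ be any closed element of $\mathcal F^{1,2}$. By (5), its bracket preserves $\mathfrak g$, and $(a,[b,c])$ is alternating. So the form is invariant. Since $B$ has constant coefficients, $D$ is a derivation.

We have $[\![P_1,P_1]\!]=2\int(P_1\theta)\cdot B$. By (7), this equals $\int u\cdot Z$ with

$$Z(a,b,c)=2\sum_{\rm cyc}[[b,c],a].$$

It is closed because $P_1$ is closed. By Lemma 2(b),

$$[\![P_1,P_1]\!]\text{ is exact}\iff\text{the Jacobi identity holds on }\mathfrak g. \tag{8}$$

Equations (6) for $p=1,2$ therefore give a Lie datum.

A substitution $u\mapsto u+X+\cdots$, with $X$ of polynomial degree $p+1$, leaves $P_i$ unchanged for $i<p$. It changes $P_p$ by $\pm dX$, where $X$ is regarded as an element of $\mathcal F^{p+1,1}$. Taking $p=1$ and using Lemma 2(b), we see that equivalent operators have the same bracket on $\mathfrak g$.

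**Injectivity.** Suppose $P$ and $Q$ have the same bracket on $\mathfrak g$ and agree in degrees below $p$. By (6), $P_p-Q_p$ is closed. It is exact, by Lemma 2(b) if $p=1$ and by Lemma 2(a) if $p\ge2$. Write $P_p-Q_p=dX$. A substitution $u\mapsto u\pm X$ then makes the operators agree through degree $p$. The degrees of these substitutions increase, so their composition converges formally.

**Surjectivity.** Take a Lie bracket as in the statement. By (∗), the 3-form $(a,[b,c])$ lifts to some $T\in\mathcal A^{0,3}$. The 3-form is $D$-invariant, so $\partial T$ evaluates to zero. By (∗), $\partial T=d\varphi$ for some $\varphi\in\mathcal A^{1,2}$.

Write $\varphi=u\cdot B+\partial Y$. Then $d(u\cdot B)=\partial(T-dY)$, so $P_1=\int u\cdot B$ is closed. By (5) and Lemma 1, it induces the given bracket. By (8), equation (6) can be solved for $P_2$.

Now let $p\ge3$, and suppose $Q=K+\dots+P_{p-1}$ satisfies the earlier equations. The sum in (6) is the component of $[\![Q,Q]\!]$ of degree $p-1$, and all lower components vanish. The identity $[\![Q,[\![Q,Q]\!]]\!]=0$ shows that this sum is closed. It is exact by Lemma 2(a), so $P_p$ exists. ∎

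We need to control the substitution in two situations.

**Proposition 3.** *Let $P$ and $Q$ be equivalent formal Hamiltonian operators.*

(a) *Give $u^i_s$ weight $\Delta_i+s$ and $\partial$ weight 1. If $P^{ij}$ and $Q^{ij}$ have weight $\Delta_i+\Delta_j-1$, the substitution can be chosen to preserve weights.*

(b) *Suppose $K=\eta\partial^k+\cdots$ with $\eta$ invertible, and $P,Q$ have differential degree at most $k$. Then the substitution can be chosen to involve no derivatives of $u$.*

*Proof.* It suffices to choose $X$ suitably at each step of the injectivity argument, since the resulting substitutions preserve the hypotheses.

(a) Give $\theta_{i,s}$ weight $1-\Delta_i+s$. Then $d$ preserves weight, and $P_p-Q_p$ has weight 1. Replace $X$ by its component of weight 1. Then $X^i$ has weight $\Delta_i$.

(b) Give $\theta_{i,s}$ differential degree $s$, and let $d_0$ be the differential of $\eta\partial^k$. Suppose the top component $X_r$ of $X$ has differential degree $r>0$. Since $dX$ has differential degree at most $k$, we have $d_0X_r=0$.

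The polynomial degree of $X_r$ is at least 2. By Lemma 2(a) for $d_0$, we have $X_r=d_0H$ with $H$ of differential degree $r-k$. Replacing $X$ by $X-dH$ lowers $r$ without changing $dX$. Repeat until $X$ has differential degree zero. ∎

## 4. The models

Let $(\mathfrak g,D)$ be any Lie datum. Let $\iota:V\to\mathfrak g$ be a subspace, with adjoint $\pi:\mathfrak g\to V^*$. For a $V$-valued field $u$, put

$$\mathcal D=\partial-D-\operatorname{ad}u.$$

Call $V$ a *slice* over an open set $\Omega\ni0$ of $V$ if the following holds. For $u$ with values in $\Omega$, each $V^*$-valued function $a$ has a unique $\mathfrak g$-valued *lift* $\tilde a$ satisfying

$$\pi\tilde a=a,\qquad\mathcal D\tilde a\in V,$$

and $a\mapsto\tilde a$ is a differential operator whose coefficients are smooth in $u$ and polynomial in its derivatives. The *model operator* of a slice is $Pa=\mathcal D\tilde a$.

**Proposition 4.**

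(a) *The model operator is Hamiltonian.*

(b) *Its constant term at $u=0$ has non-zero determinant. The map $y\mapsto\pi e^{xD}y$ is an isomorphism from $(\mathfrak g,D)$ onto its vacuum datum.*

(c) *Suppose $(\mathfrak g,D)$ is the vacuum datum of a formal Hamiltonian operator $Q$. Suppose its constant term $K$ is block diagonal, each block having the form $\eta\partial^m+(\text{lower order})$ with $m\ge1$ and $\eta$ invertible. Define $\iota v\in\ker K$ in each block by the initial conditions*
$$(a,a',\dots,a^{(m-1)})(0)=(0,\dots,0,\eta^{-1}v). \tag{9}$$
*Then $\pi a=a(0)$. If $\iota V$ is a slice, the Taylor series of its model operator is equivalent to $Q$.*

*Proof.* (a) We have $a\cdot Pb=(\tilde a,\mathcal D\tilde b)$. Since $D+\operatorname{ad}u$ is skew,

$$a\cdot Pb+b\cdot Pa=\partial(\tilde a,\tilde b). \tag{10}$$

So $P$ is skew-adjoint.

Now vary $u$ in a direction $w$. The variations of $\tilde a$ and $\tilde b$ lie in $\ker\pi=V^\perp$, whereas $\mathcal D\tilde a$ and $\mathcal D\tilde b$ lie in $V$. After integration by parts, only the variation of $\mathcal D$ contributes:

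$$\int a\cdot P'[w]\,b\,dx=-\int(\tilde a,[w,\tilde b])\,dx=\int(w,[\tilde a,\tilde b])\,dx. \tag{11}$$

The skew derivation $D+\operatorname{ad}u$ annihilates the 3-form $(\cdot,[\cdot,\cdot])$. Therefore

$$\sum_{\rm cyc}(\mathcal D\tilde c,[\tilde a,\tilde b])=\partial(\tilde c,[\tilde a,\tilde b]).$$

Together with (11), this gives (1).

(b) Put $u=0$. Then $Pa=0$ exactly when $\tilde a=e^{xD}y$ for some $y\in\mathfrak g$. By uniqueness, every $e^{xD}y$ is the lift of its projection. So the stated map is a bijection onto the kernel. In particular the kernel is finite-dimensional, and the determinant is non-zero by the Smith normal form.

The map intertwines $D$ with $d/dx$. It preserves the forms by (10). It preserves the brackets because (11) gives $[a,b]=\pi[\tilde a,\tilde b]$, and $e^{xD}$ is an automorphism.

(c) In a block of order $m$, the expression $\beta(a,b)$ has total order at most $m-1$. Its only term containing $b^{(m-1)}$ is $a\cdot\eta b^{(m-1)}$. Thus $(a,\iota v)=a(0)\cdot v$, that is, $\pi a=a(0)$.

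For an arbitrary function $a$, let $\hat a(x)\in\ker K$ be the solution whose $(m-1)$-jet at $0$ equals that of $a$ at $x$, in each block. Then $\pi\hat a=a$. The element $\partial\hat a-D\hat a$ has initial conditions $(0,\dots,0,\eta^{-1}Ka)$, so it equals $\iota Ka$.

Hence $\hat a$ is the lift of $a$ at $u=0$, and the model has constant term $K$. The isomorphism in (b) is now the identity, because $\pi e^{xD}y=y(x)$. So the model and $Q$ induce the same bracket on $\ker K$, and Theorem C applies. ∎

## 5. Proof of Theorem A

**Part 1.** Take a $k$-datum and write $\tilde a=\sum\tilde a_i$ with $\tilde a_i\in\mathfrak g_i$. The condition $\pi\tilde a=a$ says that $\tilde a_k=a$. Since $(D+\operatorname{ad}u)\mathfrak g_j\subset\mathfrak g_{\le j+1}$, the condition $\mathcal D\tilde a\in V$ reads

$$A_i(u)\,\tilde a_i=\partial\tilde a_{i+1}-\sum_{j>i}\big((D+\operatorname{ad}u)\tilde a_j\big)_{i+1},\qquad1\le i<k.$$

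Where the $A_i(u)$ are invertible, these equations determine $\tilde a_{k-1},\dots,\tilde a_1$ in turn. So $V$ is a slice.

By descending induction, $a\mapsto\tilde a_i$ has differential degree at most $k-i$, with top part $A_i^{-1}\partial\cdots A_{k-1}^{-1}\partial$. Hence the model operator

$$Pa=\partial\tilde a_1-\big((D+\operatorname{ad}u)\tilde a\big)_1$$

has differential degree at most $k$, and its part of degree $k$ is (3). For a graded datum there are no other terms. By Proposition 4(a), $P$ is a DN bracket. Finally, $\mathcal D\tilde a=\iota Pa$ and $\pi\tilde a=a$ give $\pi\mathcal D^{-1}\iota P=1$, which is (2).

**Part 2.** Let $P$ be a DN bracket of order $k$.

*Step 1: formal equivalence.* Expand $P$ in a Taylor series at any constant field. The constant term is $K=\eta\partial^k+\cdots$ with $\eta$ invertible. Let $(\mathfrak g,D)$ be the vacuum datum, and embed $V$ by (9).

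Let $E_i\subset\mathfrak g$ consist of the solutions vanishing at $0$ to order at least $k-i$. Then $E_1=V$ and $E_{k-1}=\ker\pi=V^\perp$. For $1\le i<k$, differentiation induces an isomorphism $E_i/E_{i-1}\to E_{i+1}/E_i$. Hence

$$E_i=V\oplus DV\oplus\dots\oplus D^{i-1}V\qquad(i\le k).$$

The bidifferential operator $B$ has total order at most $k$. So for $a\in E_i$ and $b\in E_j$, the function $[a,b]$ vanishes to order at least $(k-i)+(k-j)-k$. Thus $[E_i,E_j]\subset E_{i+j}$, and we have a $k$-datum.

If $P$ is homogeneous, then $K=\eta\partial^k$, $\mathfrak g_i=V^*x^{k-i}$, and $B$ is homogeneous of order $k$. In that case the datum is graded.

By Propositions 4(c) and 3(b), a formal change of coordinates, tangent to the identity, takes the Taylor series of $P$ to that of the model.

*Step 2: flat coordinates.* For a 1-form $\alpha=\alpha_j(u)\,du^j$, define $\nabla\alpha$ by

$$\frac{\partial(P\alpha)^i}{\partial u^l_k}=g^{ij}\,\nabla_l\alpha_j.$$

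The left side depends only on $u$, and it has the form $g^{ij}\,\partial\alpha_j/\partial u^l+c^{ij}_l\alpha_j$. It is a tensor, because under a change of coordinates with Jacobian $J$ we have $\bar u_k=Ju_k+(\text{terms in lower derivatives})$. So $\nabla$ is an affine connection, natural under both smooth and formal changes of coordinates. This is the connection of Doyle and Potemin.

For a model, the part (3) of degree $k$ ends in $\partial$, so the Christoffel symbols vanish. By Step 1, the torsion and curvature of $\nabla$ vanish at every point. Choose flat coordinates on a ball centred at the given point $o$.

*Step 3: from formal to smooth.* Apply Step 1 in these coordinates at an arbitrary point $z$ of the ball. The formal change of coordinates relates two systems in which the Christoffel symbols vanish, so it is affine. Being tangent to the identity, it is the identity. Thus the Taylor series of $P$ at $z$ equals the Taylor series of some model in the variable $u-z$.

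The leading coefficient of $P$ is invertible, so there is a formal inverse

$$P^{-1}=\sum_{j\ge k}C_j\,\partial^{-j}.$$

Each $C_j$ is smooth in $u$ and polynomial in its derivatives, and inversion commutes with Taylor expansion. The inverse of a model is

$$\pi\sum_{r\ge0}\big(\partial^{-1}\circ(D+\operatorname{ad}u)\big)^r\partial^{-1}\,\iota.$$

Here the coefficient of $\partial^{-j}$ is a polynomial of polynomial degree less than $j$.

It follows that all $j$-th partial derivatives of $C_j$ with respect to $u$ vanish at every $z$. So $C_j$ is a polynomial on the ball, and it equals its Taylor series at $o$. Therefore $P^{-1}$ equals the inverse of the model attached to $o$, and $P$ equals that model near $o$.

Step 1 showed that a homogeneous bracket has a graded datum. The converse follows from (3).

**Part 3.** An isomorphism of data gives a linear equivalence of the models. Conversely, an equivalence of two models fixing $0$ preserves $\nabla$, so it is linear. A linear equivalence identifies the vacuum data, and also the subspaces of solutions vanishing at $x=0$. By Proposition 4(b), it gives an isomorphism of the Lie data that respects $\ker\pi$. It therefore respects $V=(\ker\pi)^\perp$. ∎

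**Corollary 5.**

(a) *In flat coordinates, every DN bracket has rational coefficients. The matrix $(g^{ij})^{-1}=A_{k-1}(u)\cdots A_1(u)$ is polynomial of degree at most $k-1$.*

(b) *A DN bracket can be made constant locally by a change of coordinates if and only if $\mathfrak g$ is abelian.*

(c) *For $n=1$ and $k\ge3$, homogeneous DN brackets exist only for odd $k$. Up to a local change of coordinate, they are exactly*
$$\eta\,\partial^2\circ\Big(\frac1{1+\gamma u}\,\partial\Big)^{k-3}\circ\partial,\qquad\eta\ne0,\ \gamma\in\mathbb R.$$

*Proof.* Parts (a) and (b) follow directly from Theorem A and the construction in Part 1.

For (c), skew-adjointness forces $k$ to be odd. Let $v$ span $V$. Since $[v,v]=0$ and $([v,y],v)=0$ for all $y$, we have $A_1=D$ and $A_{k-1}=D$. This settles $k=3$.

Let $k\ge5$. The graded Lie algebra $\mathbb RD\ltimes\mathfrak g$ has components of dimensions $2,1,\dots,1$ and is generated in degree one. By Vergne's classification of naturally graded filiform Lie algebras [Ve], it has a non-zero element of degree one that commutes with the components of degrees $2,\dots,k-2$. This element is not a multiple of $D$, so we may take it to be $v-\gamma D$.

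Thus $A_i=(1+\gamma u)D$ for $2\le i\le k-2$, and (3) gives the formula. Conversely, these operators are Hamiltonian: for $\gamma\ne0$ they are, up to an affine change and a constant factor, the operators $H^{(k,0)}$ of [DKW]. ∎

Scalar Hamiltonian operators were classified in [DKW] through order 13. Part (c) settles the homogeneous case in all orders.

## 6. Proof of Theorem B

Let $(\mathcal V,L)$ be a classical W-algebra with operator $P$ and constant term $K$. Write $\{F_\lambda G\}=\sum_r\lambda^rF_{(r)}G/r!$, and let $\Delta$ be the diagonal matrix of weights.

### 6.1 Preliminaries

For $F\in\mathcal V$ and a function $\phi(x)$, the definition of the $\lambda$-bracket gives

$$P\,\frac{\delta(\phi F)}{\delta u}=\sum_r\frac{\phi^{(r)}}{r!}\,F_{(r)}u,\qquad F_{(r)}u_s=\partial^s\Big(P\,\frac{\delta(x^rF)}{\delta u}\Big)\Big|_{x=0}. \tag{12}$$

In particular,

$$P\,\frac{\delta(\phi L)}{\delta u}=\phi u'+\phi'\Delta u\qquad\text{for polynomials $\phi$ of degree at most }2. \tag{13}$$

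The derivation $L_{(1)}$ gives $u^i_s$ weight $\Delta_i+s$. By the Jacobi identity, $P^{ij}$ has weight $\Delta_i+\Delta_j-1$.

We also have $L_{(2)}u^i_s=s(2\Delta_i+s-1)u^i_{s-1}$. So the linear part of an element killed by $L_{(2)}$ contains no derivatives. In particular, the linear part of $L$ is $\ell\cdot u$ for a constant covector $\ell$ with $\Delta\ell=2\ell$.

Let $a,b$ be generators. A constant term can occur in $\{a_\lambda b\}$ only through $a_{(m)}b$, where $m=\Delta_a+\Delta_b-1\ge1$. The Jacobi identity gives

$$[L_{(2)},a_{(m-1)}]=(\Delta_a-\Delta_b)\,a_{(m)}.$$

Apply this to $b$. The element $a_{(m-1)}b$ has weight 1, so it is a linear combination of generators. Both it and $b$ are killed by $L_{(2)}$. Hence $(\Delta_a-\Delta_b)a_{(m)}b=0$, and, as in [FOT],

$$K=\bigoplus_\Delta\eta_\Delta\,\partial^{2\Delta-1}. \tag{14}$$

The centre is $\eta=\bigoplus\eta_\Delta$.

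### 6.2 Simplicity

**Lemma 6.** *The algebra $\mathcal V$ is simple if and only if $\eta$ is invertible.*

*Proof.* Let $\varepsilon:\mathcal V\to\mathbb C$ be evaluation at $u=0$. The derivations $F_{(r)}$, for $F\in\mathcal V$ and $r\ge0$, span a weight-graded Lie algebra $\mathfrak L$ with $[\partial,\mathfrak L]\subset\mathfrak L$.

Identify the graded tangent space at $u=0$ with $V[x]$, a polynomial $v$ acting by $u_s\mapsto v^{(s)}(0)$. By (12), the tangent vectors $\varepsilon\circ X$, for $X\in\mathfrak L$, form the subspace $\mathsf T=K(V^*[x])$. By (14), $\mathsf T=V[x]$ exactly when $\eta$ is invertible.

Suppose $\mathsf T=V[x]$. Every Poisson vertex ideal is graded, because it is stable under $L_{(1)}$. So a proper ideal lies in $\ker\varepsilon$. If it is non-zero, choose a non-zero element $G$ whose lowest polynomial-degree part $G_p$ has the least possible degree $p\ge1$. Some directional derivative of $G_p$ is non-zero, and this direction is $\varepsilon\circ X$ for some $X\in\mathfrak L$. Then $XG$ lies in the ideal and has a non-zero part of degree $p-1$, a contradiction.

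Now suppose $\mathsf T\ne V[x]$. Put

$$I=\{G\in\mathcal V:\varepsilon(YG)=0\text{ for all }Y\in U(\mathfrak L)\}.$$

By the Leibniz rule, $I$ is a proper graded ideal stable under $\mathfrak L$. It is stable under $\partial$, since $\varepsilon\circ\partial=0$ and $\partial$ normalizes $\mathfrak L$. So it is a Poisson vertex ideal.

Let $\mathfrak L_0=\{X\in\mathfrak L:\varepsilon\circ X=0\}$, so that $\mathfrak L/\mathfrak L_0\cong\mathsf T$. By the Poincaré–Birkhoff–Witt theorem, the functionals $\varepsilon\circ Y$ are spanned by those in which $Y$ is an ordered monomial in a homogeneous basis of a complement to $\mathfrak L_0$.

The graded dimension of $\mathcal V/I$ is therefore at most that of $\operatorname{Sym}\mathsf T$. In some weight this is strictly smaller than the graded dimension of $\operatorname{Sym}V[x]$, which is that of $\mathcal V$. All weight spaces are finite-dimensional, so $I\ne0$. ∎

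### 6.3 The algebras $\mathcal W(\mathfrak g,f)$

Let $\mathfrak g$ be quadratic with a triple $(e,h,f)$. Take $D=\operatorname{ad}f$ and $V=\mathfrak g^e$, the centralizer of $e$. Then $V^\perp=[e,\mathfrak g]$, and $\pi$ identifies $\mathfrak g^f$ with $V^*$.

Define $R:\mathfrak g\to\mathfrak g$ to be zero on $V$ and, on $[f,\mathfrak g]$, inverse to $\operatorname{ad}f:[e,\mathfrak g]\to[f,\mathfrak g]$. The conditions on a lift are equivalent to

$$\tilde a=a+R(\partial-\operatorname{ad}u)\tilde a.$$

The operator $R(\partial-\operatorname{ad}u)$ strictly raises eigenvalues of $\operatorname{ad}h$, so it is nilpotent. Thus $V$ is a slice, and the model operator is polynomial. It is the Dirac bracket of the current algebra on $f+\mathfrak g^e$. Up to sign conventions, this is the definition of $\mathcal W(\mathfrak g,f)$ in [FOT, §2].

Put $L_{\mathfrak g}=(f,u)+\frac12(u,u)$. A direct calculation gives

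$$\mathcal D\Big(\phi\,(f+u)+\tfrac12\phi'h-\tfrac12\phi''e\Big)=\phi u'+\phi'\big(1+\tfrac12\operatorname{ad}h\big)u-\tfrac12\phi'''e.$$

The right side lies in $V$, and $e,h\in V^\perp$. So the argument of $\mathcal D$ is the lift of $\delta(\phi L_{\mathfrak g})/\delta u$. By (12), we obtain a classical W-algebra with $\Delta=1+\frac12\operatorname{ad}h$ and $c=-\frac12(e,f)$. It is simple by Proposition 4(b) and Lemma 6.

### 6.4 Every simple algebra arises

Let $(\mathcal V,L)$ be simple. By Lemma 6, its vacuum datum $(\mathfrak g,D)$ is defined. By (14), the component of $\mathfrak g$ in the block of weight $\Delta$ consists of the polynomials of degree at most $2\Delta-2$. These are the vacuum-preserving modes, and (7) is their linearized bracket. So $\mathfrak g$ is the Lie algebra of [BW, FOT], and its form is determined by the centre.

For $\deg\phi\le2$ we have $\phi\ell\in\mathfrak g$. The part of (13) that is linear in $u$ has the form

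$$P_1(\phi\ell)+K(\cdots)=\phi u'+\phi'\Delta u.$$

Pair this with $a\in\mathfrak g$ and integrate, taking $u$ compactly supported. The term containing $K$ disappears, and (7) gives

$$[\phi\ell,a]=\phi a'-\phi'(\Delta-1)a. \tag{15}$$

It follows that

$$f=\ell,\qquad h=2x\ell,\qquad e=-x^2\ell \tag{16}$$

form an $\mathfrak{sl}_2$-triple with $\operatorname{ad}f=D$.

By (15), in the block of weight $\Delta$, the space $\mathfrak g^e$ consists of the constant covectors multiplied by $x^{2\Delta-2}$. This is the subspace $\iota V$ defined by (9). On it, $1+\frac12\operatorname{ad}h$ acts as $\Delta$.

Propositions 4(c) and 3(a) now give a weight-preserving formal substitution, tangent to the identity, from $P$ to the operator of $\mathcal W(\mathfrak g,f)$. All weights are positive, so this substitution and its inverse are polynomial. It is therefore an isomorphism of Poisson vertex algebras.

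It remains to compare the Virasoro elements. Under this isomorphism, $L$ and $L_{\mathfrak g}$ both have weight 2 and linear part $\ell\cdot u$. Their difference $G$ is thus a quadratic form in the generators of weight 1. Both elements generate $\partial$, so $P\,\delta G/\delta u=0$. The linear part of this equation is $K\,\delta G/\delta u=0$, which forces $G=0$.

### 6.5 Uniqueness

An isomorphism preserving $L$ preserves weights and commutes with $L_{(2)}$. By §6.1, it is a constant linear change of generators composed with a substitution tangent to the identity. Both preserve the vacuum datum and the linear part of $L$. Hence they preserve the triple (16).

For $\mathcal W(\mathfrak g,f)$, we have $\ell=\pi f$. The isomorphism $y\mapsto\pi e^{x\operatorname{ad}f}y$ of Proposition 4(b) sends $f,h,e$ to $\ell,\ 2x\ell,\ -x^2\ell$. So the W-algebra determines the quadratic Lie algebra and its triple. This completes the proof of Theorem B. ∎

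### 6.6 A consequence and a counterexample

**Corollary 7.** *Suppose a simple classical W-algebra has no generator of weight 1 and exactly one generator of weight 2. Then it is $\mathcal W(\mathfrak g,f)$ for a simple Lie algebra $\mathfrak g$.*

*Proof.* Let $\mathfrak s=\langle e,h,f\rangle$. Generators of weight $\Delta$ correspond to $\mathfrak s$-summands of $\mathfrak g$ of dimension $2\Delta-1$. There is no trivial summand, so $[\mathfrak s,\mathfrak g]=\mathfrak g$. Hence any ideal containing $\mathfrak s$ is all of $\mathfrak g$.

The only three-dimensional summand is $\mathfrak s$ itself. A proper ideal $\mathfrak a$ therefore has no three-dimensional summand, and so it is orthogonal to $\mathfrak s$. Then the ideal $\mathfrak a^\perp$ contains $\mathfrak s$. Thus $\mathfrak a^\perp=\mathfrak g$ and $\mathfrak a=0$. ∎

**Example 8 (degenerate centre).** Take a Virasoro generator $L$ with $c\ne0$. Add generators $Y$ and $W$ with

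$$\{L_\lambda Y\}=(\partial+3\lambda)Y,\qquad\{L_\lambda W\}=(\partial+4\lambda)W,$$

$$\{Y_\lambda Y\}=\{Y_\lambda W\}=0,\qquad\{W_\lambda W\}=t\,(\partial+2\lambda)Y^2.$$

The Jacobi identities not involving $L$ hold because $Y$ commutes with $Y$ and $W$. The only other identity affected by $t$ is the one for $(L,W,W)$. It expresses the covariance of $Y\circ\partial\circ Y$ as an operator from densities of weight $-3$ to densities of weight $4$. This holds because the middle factor $\partial$ acts on densities of weight zero.

The constant and linear terms of the brackets do not depend on $t$. So neither do the centre and the vacuum-preserving algebra.

The space of weight 4 is spanned by $W,\ L'',\ L^2,\ Y'$. Suppose $G$ in this space satisfies $\{L_\lambda G\}=(\partial+4\lambda)G$. The coefficients of $\lambda^5$, $\lambda^3$ and $\lambda^2$ exclude $L''$, $L^2$ and $Y'$ in turn, so $G$ is a multiple of $W$. The vanishing of $\{W_\lambda W\}$ is therefore an invariant of $(\mathcal V,L)$, and the algebras with $t=0$ and $t=1$ are not isomorphic.

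## References

- [BP] A. V. Balandin, G. V. Potemin, *On non-degenerate differential-geometric Poisson brackets of third order*, Russian Math. Surveys 56 (2001).
- [BW] P. Bowcock, G. M. T. Watts, *On the classification of quantum W-algebras*, Nucl. Phys. B379 (1992), 63; hep-th/9111062.
- [CC] G. Carlet, M. Casati, *On the structure of homogeneous local Poisson brackets*, arXiv:2505.01138.
- [CV] M. Casati, R. Vitolo, *Doyle–Potëmin canonical form of homogeneous Hamiltonian operators*, arXiv:2612.04213.
- [DK] A. De Sole, V. G. Kac, *The variational Poisson cohomology*, arXiv:1106.0082; *Essential variational Poisson cohomology*, arXiv:1106.5882.
- [DKV] A. De Sole, V. G. Kac, D. Valeri, *Structure of classical (finite and affine) W-algebras*, arXiv:1404.0715.
- [DKW] A. De Sole, V. G. Kac, M. Wakimoto, *On classification of Poisson vertex algebras*, Transform. Groups 15 (2010), 883–907.
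- [DN] B. A. Dubrovin, S. P. Novikov, *Hamiltonian formalism of one-dimensional systems of hydrodynamic type and the Bogolyubov–Whitham averaging method*, Soviet Math. Dokl. 27 (1983); *On Poisson brackets of hydrodynamic type*, ibid. 30 (1984).
- [Do] P. W. Doyle, *Differential geometric Poisson bivectors in one space variable*, J. Math. Phys. 34 (1993).
- [FOT] L. Fehér, L. O'Raifeartaigh, I. Tsutsui, *The vacuum preserving Lie algebra of a classical W-algebra*, hep-th/9307190 (1993).
- [FPV] E. V. Ferapontov, M. V. Pavlov, R. F. Vitolo, *Projective-geometric aspects of homogeneous third-order Hamiltonian operators*, arXiv:1401.7235; *Towards the classification of homogeneous third-order Hamiltonian operators*, arXiv:1508.02752.
- [Ge] E. Getzler, *A Darboux theorem for Hamiltonian operators in the formal calculus of variations*, Duke Math. J. 111 (2002).
- [Ma] A. Ya. Maltsev, *On the canonical forms of the multi-dimensional averaged Poisson brackets*, arXiv preprint, February 2015.
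- [Mo] O. I. Mokhov, *Symplectic and Poisson structures on loop spaces of smooth manifolds, and integrable systems*, Russian Math. Surveys 53 (1998), 515–622.
- [Ol] P. J. Olver, *Applications of Lie Groups to Differential Equations*, 2nd ed., Springer, 1993.
- [Po] G. V. Potemin, *On Poisson brackets of differential-geometric type*, Soviet Math. Dokl. 33 (1986); *On third-order Poisson brackets of differential geometry*, Russian Math. Surveys 52 (1997).
- [Ve] M. Vergne, *Cohomologie des algèbres de Lie nilpotentes. Application à l'étude de la variété des algèbres de Lie nilpotentes*, Bull. Soc. Math. France 98 (1970), 81–116.
- [VV] P. Vergallo, R. Vitolo, *Projective geometry of homogeneous second-order Hamiltonian operators*, Nonlinearity 36 (2023), 5311–5333.
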